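# Proof of the existence of a wild Lorenz attractor in the three-dimensional Hénon map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on an open set of parameter values, the discrete Lorenz attractor of the three-dimensional Hénon map is wild: it contains a hyperbolic set whose stable and unstable manifolds are tangent. The attractor is also transitive and contains a heterodimensional cycle. All three properties survive $C^1$-small perturbations. The map agrees with a flow to all orders, so perturbation series do not detect the required splitting of separatrices. We deduce the splitting from the Galois theory of periodic points of quadratic polynomials.

## 1. Introduction and main results

This paper answers the question of whether the three-dimensional Hénon map
$$f:\quad \bar x=y,\qquad \bar y=z,\qquad \bar z=M_1+Bx+M_2y-z^2 \tag{1}$$
has a wild attractor. Gonchenko, Ovsyannikov, Simó and Turaev [1] discovered Lorenz-shaped attractors in (1) in 2005. They argued that these attractors are robustly chaotic and yet contain persistent homoclinic tangencies. Capiński, Turaev and Zgliczyński [2] proved the first half of this prediction. We prove the second half.

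Near $p_*=(M_1,M_2,B)=(-1/4,1,1)$, the map $f^2$ is close to a shift along the Shimizu–Morioka system
$$\dot x=y,\qquad \dot y=(1-z)x-\lambda y,\qquad \dot z=-\alpha z+x^2, \tag{2}$$
which has a Lorenz attractor by [2]. Suitable periodic perturbations of a Lorenz attractor create homoclinic tangencies and heterodimensional cycles [3, 4], but those arguments choose the perturbation freely. Family (1) offers no such freedom, and its deviation from a flow is smaller than any power of the distance to $p_*$.

The wild attractors of [5, 6] are constructed geometrically, and the blenders found in Hénon-like families [7] are saddle sets. We know of no earlier proof that an attractor of (1) is both pseudohyperbolic and wild.

### 1.1. Wild pseudohyperbolic attractors

A bounded open set $D$ is *absorbing* if $f(\overline D)\subset D$. Its attractor is $\mathcal A=\bigcap_{n\ge0}f^n(D)$. The attractor is *pseudohyperbolic* if it has a dominated invariant splitting $E^{ss}\oplus E^{cu}$ such that the lines $E^{ss}$ are uniformly contracted and areas in the planes $E^{cu}$ are uniformly expanded. This property is $C^1$-open and excludes stable periodic orbits [3].

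Following Newhouse [8], a transitive hyperbolic set is *wild* if its stable and unstable manifolds have a tangency for all nearby maps.

**Theorem 1.** *Every neighbourhood of $p_*$ contains a non-empty open set of parameters for which (1) has an absorbing domain $D$ whose attractor $\mathcal A$ has the following properties.*

1. *$\mathcal A$ is pseudohyperbolic, contains a saddle fixed point $O$, and has a dense orbit.*
2. *$\mathcal A$ contains a transitive hyperbolic set $\Lambda$, with one-dimensional unstable manifolds, such that $W^u(\Lambda)$ and $W^s(\Lambda)$ have a tangency.*
3. *$\mathcal A$ contains a hyperbolic periodic orbit $Q$ with $\dim W^u(Q)=2$, such that $W^u(\Lambda)$ meets $W^s(Q)$ and $W^u(Q)$ meets $W^s(\Lambda)$.*

*These properties hold for every diffeomorphism sufficiently $C^1$-close to $f$ on $\overline D$.*

The proof gives no lower bound on the size of these parameter sets, and it does not address parameters far from $p_*$.

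### 1.2. The Lorenz attractor of the normal form

Let $X$ be the vector field (2), $X^t$ its flow, $\eta=(\alpha,\lambda)$, and $R(x,y,z)=(-x,-y,z)$ its symmetry. Let $\lambda_1>0>\lambda_2>\lambda_3$ be the eigenvalues at the origin $O$, and put $\varepsilon=1-|\lambda_2|/\lambda_1$.

By [2, Theorems 5 and 6], there is a point $\eta_*$ on the curve $\varepsilon=0$ at which the separatrices of $O$ form a homoclinic butterfly with separatrix value $A\in(0.62,0.63)$. The splitting parameter $\mu$ changes sign at $\eta_*$ along this curve. (The computation in [2] gives opposite signs at the ends of an interval and bounds $A$ for any loop within it. The analytic function $\mu$ has finitely many zeros there, and we take one at which it changes sign.) This is our only computer assisted input.

For $\varepsilon>0$ and $\mu<0$ put $c=A|\mu|^{-\varepsilon}$. On a cross-section $\Pi$ near $O$ take coordinates $(U,V)$, where $|\mu|U$ measures the signed distance to $W^s_{loc}(O)$. As $\eta\to\eta_*$ with $c$ in a compact subset of $(1,2)$, the Poincaré map has the form [9, §2]
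$$\bar U=\big(c|U|^{1-\varepsilon}(1+o(1))-1\big)\operatorname{sgn}U,\qquad \bar V=V_*\operatorname{sgn}U+o(1). \tag{3}$$
Here $\partial\bar U/\partial U=c|U|^{-\varepsilon}(1+o(1))$, and the derivatives in $V$ are $o(1)$.

By [9], this map satisfies the Afraimovich–Bykov–Shilnikov conditions [10]. So the flow has a pseudohyperbolic Lorenz attractor $\mathcal A_0$, which is close to the butterfly and meets $\Pi$ in $|U|\le1+o(1)$. When $c>\sqrt2$, the expansion argument of Williams [11] gives the following property.

**(W)** *The images of any arc of an unstable manifold in $\Pi$ meet every stable leaf through $\{|U|\le0.9\}$.*

Unstable manifolds of periodic orbits are tangent to $E^{cu}$. They are therefore transverse to strong stable leaves and to all stable manifolds.

We need the normal form of [1] in the following version, derived in the Appendix.

**Lemma 2.** *There is a polynomial map $(s,\eta)\mapsto(M_1,M_2,B)$ which equals $p_*$ at $s=0$ and is a local diffeomorphism for small $s>0$, such that in suitable coordinates $f(O)=O$ and*
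$$f=R\circ\big(\mathrm{id}+sX+O(s^{3/2})\big).$$
*The right-hand side is analytic in $\sqrt s$, $\eta$ and the coordinates.*

Put
$$\Phi=f^{2N},\qquad s=\tau/(2N).$$
By convergence of Euler's method on a complex neighbourhood, $\Phi\to X^\tau$ as $N\to\infty$, with all derivatives in the coordinates and in $(\tau,\eta)$.

Take for $D$ a small symmetric neighbourhood of $\mathcal A_0$ with $X$ pointing strictly inward on its boundary. For large $N$ it is absorbing for $f$, and its attractor is pseudohyperbolic.

### 1.3. Wild attractors in global bifurcations

Map (1) is the limit of rescaled first-return maps at several homoclinic and heteroclinic bifurcations [12, 13]. The conclusions of Theorem 1 are $C^1$-open. Hence any family whose rescaled return maps converge to one of the maps in Theorem 1 has, on an open set of its own parameters, a transitive wild pseudohyperbolic attractor. No perturbation outside the family is needed.

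### 1.4. Main steps of the proof

A saddle periodic orbit of the flow continues to a normally hyperbolic invariant circle $C$ of $\Phi$. Each point $q\in W^s(C)$ lies on the strong stable leaf of one point $\theta^s(q)\in C=\mathbb R/\mathbb Z$, called its *stable phase*. The *unstable phase* $\theta^u$ on $W^u(C)$ is defined in the same way.

An *arch* of $C$ is a $C^1$ curve $q(t)$ in $W^u(C)\cap W^s(C)$, defined on a bounded open interval $I$, such that:

- $W^u(C)$ is transverse to the strong stable leaf at $q(t)$, and $\theta^s(q(t))=t \bmod 1$;
- a continuous lift $\psi(t)$ of $\theta^u(q(t))$ tends to $+\infty$ at both ends of $I$, or to $-\infty$ at both ends.

The function $\psi$ is locally inverse to the scattering map of [14]. For a flow it is a translation, so flows have no arches.

**Theorem 3.** *There are parameters $\eta_0$ arbitrarily close to $\eta_*$, a number $\tau_0>0$ and a periodic orbit $\Gamma\subset\mathcal A_0$ with the following property. Given a neighbourhood of $(\tau_0,\eta_0)$, for every large even $N$ it contains a point $(\tau,\eta)$ at which the circle $C$ near $\Gamma$ has an arch and an irrational rotation number of bounded type.*

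**Theorem 4.** *Let a smooth three-dimensional diffeomorphism $\Phi$ have a saddle circle $C$, in the sense of Section 2, on which it is $C^3$-conjugate to an irrational rotation. Suppose $C$ has an arch. Then there are a transitive hyperbolic set $\Lambda$ with one-dimensional unstable manifolds, a periodic point $P\in\Lambda$, and a hyperbolic periodic point $Q$ with $\dim W^u(Q)=2$, such that for all $C^1$-close maps:*

1. *$W^u(\Lambda)$ has a tangency with $W^s(P)$;*
2. *$W^u(\Lambda)$ meets $W^s(Q)$, and $W^u(Q)$ meets $W^s(P)$;*
3. *$W^u(C)\subset\overline{W^u(P)}$, and every curve that crosses $W^s(C)$ transversally also crosses $W^s(P)$ transversally.*

Theorem 3 is proved in Section 3. We make a second circle $C'$ resonant. Bousch's theorem [15, 16] implies that, for generic parameters, two fixed points on $C'$ have different strong unstable multipliers. The difference may be extremely small, but it accumulates without bound when a separatrix of $O$ stays near $C'$ for a long time. This forces the separatrix to cross $W^s(C)$. For other uses of monodromy to separate multipliers, see [17].

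Theorem 4 is proved in Section 4. The set $\Lambda$ is a blender [18], and the tangency comes from the folding argument of Bonatti and Díaz [19]. We also borrow the ideas of building blenders along normally hyperbolic manifolds [20] and from irrational rotations [21]. Section 5 proves transitivity and completes the proof of Theorem 1.

## 2. Some notations

We write $a\asymp b$ if $a/b$ lies between two positive constants. Invariant manifolds of a periodic point are those of its whole orbit. Curves and surfaces in an invariant manifold are continuous in its intrinsic topology, and phases along them are lifted to $\mathbb R$.

We call $C$ a *saddle circle* if it has $C^3$ coordinates $(u,\theta,v)$, with $|u|,|v|\le\delta$, in which the map is
$$\bar u=u\,a_1,\qquad \bar\theta=g(\theta)+uv\,a_2,\qquad \bar v=v\,a_3. \tag{4}$$
Here the $a_i$ are $C^1$ functions of $(u,\theta,v)$, with $a_1\ge1/\kappa$ and $0<a_3\le\kappa<1$. Thus $W^s_{loc}=\{u=0\}$, $W^u_{loc}=\{v=0\}$, and the strong leaves in them are the lines $\theta=\mathrm{const}$.

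Suppose the flow has a saddle periodic orbit of period $T$ with positive multipliers. By the theory of normal hyperbolicity [22], for large $N$ the map $\Phi$ has a nearby saddle circle. The coordinates can be taken $C^5$, also in the parameters, and convergent to those of the flow. In the limit, $g(\theta)=\theta+\tau/T$.

The next lemma is a form of Shilnikov's boundary value problem [23]. Its proof is in the Appendix.

**Lemma 5.** *Let $\delta$ be small and $dg/d\theta$ close to $1$. For all large $n$, any data $(u_n,\theta_0,v_0)$ with $|u_n|,|v_0|\le\delta$ determine a unique orbit segment $(u_j,\theta_j,v_j)_{j=0}^n$ of (4). The quantities $u_0$, $v_n$ and $\theta_j-g^j(\theta_0)$ are $O(\kappa_0^n)$, together with their first derivatives in the data and the parameters. The constant $\kappa_0<1$ depends only on $\kappa$.*

## 3. Establishing an arch

### 3.1. Multipliers of periodic orbits

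**Lemma 6.** *For all parameters, $f^n$ has finitely many fixed points. For $n\ge3$ there is a non-zero polynomial $\mathcal P_n(M_1,M_2,B)$ such that, wherever $\mathcal P_n\ne0$:*

- *no fixed point of $f^n$ has multiplier $1$;*
- *no two distinct orbits of minimal period $n$ have a common multiplier.*

*Proof.* We work over $\mathbb C$. Fixed points of $f^n$ correspond to $n$-periodic solutions of
$$x_{k+3}=M_1+Bx_k+M_2x_{k+1}-x_{k+2}^2 .$$
These satisfy $\max|x_k|^2\le|M_1|+(1+|M_2|+|B|)\max|x_k|$. They form a bounded algebraic set, which is therefore finite.

The bound is locally uniform in the parameters. So the parameters with a multiplier $1$ form an algebraic set $\mathcal D$, and the solutions form a covering of its complement.

On the line $M_2=B=0$ the recurrence is the quadratic map $x\mapsto M_1-x^2$. This line is not contained in $\mathcal D$, so $\mathbb C^3\setminus\mathcal D$ is non-empty and connected. Bousch's theorem ([15]; see also [16, Theorem 7.1]) states that analytic continuation in the quadratic family realizes every permutation of the orbits of minimal period $n$. The same is then true over $\mathbb C^3\setminus\mathcal D$.

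The set of parameters at which two such orbits share a multiplier is constructible. If it lies in no hypersurface, it has interior. The resultant of the characteristic polynomials of some pair of orbits then vanishes on an open set. By continuation, *every* pair shares a multiplier at *every* parameter outside $\mathcal D$. It remains to find one pair that does not.

Take $M_1$ large and $M_2=B=0$. The orbits are coded by the signs in $x_k\approx\pm\sqrt{M_1}$. Choose one orbit with a single minus sign per period, and one with two adjacent minus signs. Their large multipliers $m=\prod(-2x_k)$ have opposite signs, and their sums $\sum x_k$ differ.

For small $M_2\neq0$ and $B=0$ the multipliers are $m$, $(-M_2)^n/m$ and $0$. Hence, for small $B\ne0$, only the smallest multipliers can coincide. The ratios $r_k$ of consecutive terms of a solution of the linearized recurrence satisfy
$$r_kr_{k+1}r_{k+2}=B+M_2r_k-2x_{k+2}r_kr_{k+1}.$$
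The implicit function theorem gives a small periodic solution, and the smallest multiplier is
$$\prod r_k=\Big(-\frac{B}{M_2}\Big)^n\Big(1-\frac{2B}{M_2^2}\sum x_k+O(B^2)\Big).$$
This differs between the two orbits for small $B\neq0$. ∎

### 3.2. Choice of the flow

**Lemma 7.** *There are $\eta_0$ arbitrarily close to $\eta_*$, with $c$ close to $1.77$, for which $\mathcal A_0$ contains periodic orbits $\Gamma,\Gamma'$ with positive multipliers and periods $T,T'$, and a separatrix of $O$ lies in $W^s(\Gamma')$. Moreover, the splitting $d$ of this connection and the ratio $e=T'/T$ are local coordinates in the parameter plane at $\eta_0$.*

*Proof.* Let $c_*=1.769\ldots$ be the real root of $c^3=2c+2$. Consider parameters near $\eta_*$ in a band where $|c-c_*|$ is at most a small fixed constant.

The limit $U\mapsto cU-\operatorname{sgn}U$ of (3) has the period-two orbit $\pm1/(1+c)$ and a period-three orbit through $(c^2-c-1)/(c^3-1)$. At $c_*$ their points are approximately $\pm0.361$ and $0.080,\,-0.859,\,-0.520$. They continue to periodic orbits $\Gamma'$ and $\Gamma$, respectively. The multipliers are positive because $\partial\bar U/\partial U>0$.

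The return time to $\Pi$ on these orbits is
$$\lambda_1^{-1}\ln(1/|\mu U|)+t_0+o(1)$$
with a constant $t_0$. Indeed, near $O$ the logarithm of the unstable coordinate grows at the rate $\lambda_1+O(\text{distance to }O)$. The integral of the correction converges to its integral along the incoming and outgoing parts of the butterfly. By symmetry, these limits are the same for both loops.

The geometric mean of $|U|$ is about $0.329$ on $\Gamma$ and $0.361$ on $\Gamma'$. Hence $T/3-T'/2\asymp1$, while $T\to\infty$. Therefore
$$e<2/3,\qquad e\to2/3\quad\text{as }\varepsilon\to0. \tag{5}$$

One separatrix meets $\Pi$ successively near $U=-1,\ 1-c,\ 1+c-c^2$. Since
$$1+c-c^2+\frac1{1+c}=\frac{2+2c-c^3}{1+c},$$
its splitting $d$ from $W^s(\Gamma')$ has opposite signs on the two borders of the band. Both $d$ and $e$ are analytic in $\eta$.

Take a small parameter rectangle with horizontal sides $\varepsilon=\varepsilon_1$ and $\varepsilon=\varepsilon_2\ll\varepsilon_1$, and with vertical sides on opposite sides of $\eta_*$. On one vertical side $\mu>0$. On the other, $\mu<0$ and $c<1$. Every path between these sides traverses the band and meets $\{d=0\}$. So $\{d=0\}$ contains a continuum joining the horizontal sides.

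By (5), $e$ is not constant on this continuum. The set $\{d=0\}$ is a countable union of points and analytic arcs, so $e$ is non-constant on one of the arcs. Near a general point of that arc there are coordinates $(t,e)$ in which $d$ is $t^k$ times a non-vanishing function.

If $k=1$ we are done. Otherwise, let $\gamma$ be the unstable multiplier of $\Gamma'$ at this point. By (W), both halves of $W^u(\Gamma')$ contain transverse homoclinic orbits. On a section through $\Gamma'$, curves of $W^s(\Gamma')$ therefore accumulate on $W^s_{loc}(\Gamma')$ from both sides.

Given $\nu>0$, in a small enough neighbourhood their heights $h_m$ satisfy, for large $m$,
$$|h_m|\ge(\gamma+\nu)^{-m},\qquad \|h_m\|_{C^1}\le(\gamma-\nu)^{-m},$$
where the norm includes parameter derivatives. For one of the two sides, the equation $d=h_m$ has solutions near our point. At these solutions
$$|\partial_td|\ge \mathrm{const}\,(\gamma+\nu)^{-m(k-1)/k}\gg(\gamma-\nu)^{-m}$$
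if $\nu$ is small. The new connection thus has a splitting with non-zero $t$-derivative, and we use it in place of the old one. ∎

Fix such an $\eta_0$ and put $\tau_0=T'(\eta_0)$. Let $C,C'$ be the circles of $\Phi$ near $\Gamma,\Gamma'$.

### 3.3. Crossings and arches

For the rest of Section 3, $(u,\theta,v)$ are the coordinates (4) near $C'$, with $\theta$ lifted to $\mathbb R$. The lift of $\Phi$ advances $\theta$ by approximately $1$.

Parametrize the separatrix so that $\varphi(t+1)=\Phi(\varphi(t))$. The linearizing parametrization does this, depends smoothly on the parameters, and converges to that of the flow. Choose its origin so that the arc $L=\varphi([0,9])$ lies in $|v|<\delta/2$, with $\theta(\varphi(t))\approx t$. Put
$$\mathcal R=\{-1\le\theta\le10,\ |v|\le\delta\}.$$

We say that $\Phi$ has a *crossing* if $W^s(C)$ contains a graph $u=\xi(\theta,v)$ over $\mathcal R$, with $\|\xi\|_{C^1}<\delta_1$, such that $u-\xi(\theta,v)$ takes alternating signs at four successive points of $L$.

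**Lemma 8.** *If $\delta_1$ is small and $\Phi$ is close to $X_{\eta_0}^{\tau_0}$, then a crossing implies that $C$ has an arch.*

*Proof.* We first show that $W^u(C)$ contains a surface bordering the separatrix.

In this proof, $(x,y,z)$ are coordinates in a small cube around $O$, along the unstable, weak stable and strong stable directions. We choose them so that $W^s_{loc}(O)=\{x=0\}$ and $W^u_{loc}(O)=\{y=z=0\}$, and our separatrix leaves in $x>0$. The cone $\{|z|\le y\}$ is forward invariant in the cube. Inside it, each iteration multiplies $y$ by a factor between two constants in $(0,1)$. The planes $E^{cu}$ project isomorphically to the $(x,y)$-plane.

By (W), $W^u(\Gamma)$ crosses $W^s(O)$ along an orbit. This orbit is tangent to $E^{cu}$, so it enters $O$ along the $y$-axis, say from $y>0$. Near it take a short arc $\ell\subset W^u(C)$ which starts on $x=0$ and goes into $x>0$. Let $S_0\subset W^u(C)$ be a thin quadrilateral in the cone, with sides $\ell$, $\Phi(\ell)$, an arc in $x=0$, and a fourth side in $x>0$.

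Glue the surfaces $\Phi^j(S_0)$, $j\ge0$, along the arcs $\Phi^j(\ell)$. Discard points once they have left the cube through its face $x=x_0$. The images of the fourth side leave in a bounded number of steps. So for some $y_0>0$, independent of $\Phi$, the resulting surface has no boundary over $(0,x_0)\times(0,y_0)$.

Only finitely many $j$ contribute over a compact subset of this rectangle. The projection is thus a proper local diffeomorphism, hence a covering. One of its sheets is a graph
$$z=Z(x,y),\qquad |Z|\le y.$$
We extend $Z$ by zero to $y=0$. On the glued surface, $\Phi$ increases the lifted phase $\theta^u$ by approximately $T'/T$. Since $j\to\infty$ as $y\to0$, we obtain
$$\theta^u\to+\infty\quad\text{as }y\to0. \tag{6}$$

Choose $k$ such that $L$ is the $\Phi^k$-image of a segment $x\in[x_1,x_2]\subset(0,x_0)$ of the $x$-axis. Let $H(x,y)$ be the value of $u-\xi(\theta,v)$ at $\Phi^k(x,y,Z(x,y))$.

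The vector $D\Phi^k(0,1,Z_y)$ lies in $E^{cu}$, which depends continuously on the point and on the map. For the flow at $\eta_0$ and $y=0$, this vector is not tangent to the separatrix. It is therefore transverse to $W^s(\Gamma')=\{u=0\}$.

After decreasing $y_0$ and $\delta_1$, we thus have $|H_y|\ge b$ for $0<y<y_0$, with $b>0$ independent of $\Phi$. We may also assume $|H(x,0)|<by_0/2$. The zeros of $H$ in $y>0$ then form a graph $y=Y(x)$ over the set where $H(x,0)$ and $H_y$ have opposite signs.

Because of the four alternating signs, this set has a component with both ends inside $(x_1,x_2)$. At both ends $Y\to0$. Over this component we get a curve in $W^u(C)\cap W^s(C)$, and by (6) $\theta^u\to+\infty$ at both its ends.

The curve is tangent to $E^{cu}$, so it is nowhere tangent to a strong stable leaf. Hence $\theta^s$ is a regular parameter on it. This parameter is bounded because the graph of $\xi$ is a compact rectangle in $W^s(C)$. ∎

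### 3.4. Application to the Hénon map

*Proof of Theorem 3.* Normalize $d$ to be the value of $u(\varphi(0))$ for the flow. Fix a small closed square centred at $\eta_0$ in the coordinates $(d,e)$, and then a large even $N$. By Lemma 8, it suffices to find a crossing at a parameter where $C$ has a rotation number of bounded type.

**Step 1. Making $C'$ resonant.** Let $g$ be the lifted circle map of $C'$. The mean over $\theta$ of $g(\theta)-\theta-1$ is $C^1$-close to $\tau/T'-1$. It therefore vanishes on a graph that is $C^1$-close to $\tau=T'(\eta)$.

By Lemma 6, $\Phi$ has finitely many fixed points. So on this graph $g(\theta)-\theta-1$ takes both signs, which is an open condition. Replace the graph by a $C^1$-close polynomial graph $\tau=\tau(\eta)$ on which the condition still holds. After adding a small constant to $\tau(\eta)$, the restriction of $\mathcal P_{2N}$ to the graph is not identically zero. From now on $\tau=\tau(\eta)$.

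Call $\eta$ *good* if $\mathcal P_{2N}\ne0$ there. At a good parameter, $\Phi$ has two hyperbolic fixed points on $C'$, one attracting and one repelling within $C'$. They belong to different orbits of $f$.

The map $f^2$ preserves $C'$, by local uniqueness of the circle, and has rotation number $1/N$ on it. Since $N$ is even, both points have minimal period $2N$ under $f$. By Lemma 6, we may label them $P_1,P_2$ so that their strong unstable multipliers satisfy
$$\gamma_1<\gamma_2. \tag{7}$$

**Step 2. Fixing the rotation number of $C$.** The circle map of $C$ is $C^1$-close, in $(\theta,\eta)$, to $\theta\mapsto\theta+e$. It increases strictly along every parameter direction with $\Delta e>|\Delta d|/2$. A strict increase of a circle map strictly increases an irrational rotation number.

Hence each irrational value near $e(\eta_0)$ is attained on a graph $e=e(d)$ which crosses the square and has Lipschitz constant at most $1/2$. We call these graphs *level curves* when the value is of bounded type. There are uncountably many, and they are pairwise disjoint.

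**Step 3. Stable sheets near $C'$.** By (W), the half $u>0$ of $W^u_{loc}(\Gamma')$ contains orbits tending to $\Gamma$ and to $\Gamma'$. Along them, $W^s(\Gamma)$ and $W^s(\Gamma')$ cross $v=0$ transversally. Compact pieces of these manifolds are thus graphs $u=\xi_0(\theta,v)>0$ and $u=\zeta_0(\theta,v)>0$ over $|\theta|\le30$ and small $|v|$. They persist as pieces of $W^s(C)$ and $W^s(C')$.

Let $\Phi_0$ be $\Phi$ followed by $\theta\mapsto\theta-1$. Its circle map has fixed points, so the iterates of that map move $\theta$ by less than $1$. Pull the two graphs back by $\Phi_0^n$ inside the coordinate neighbourhood. By Lemma 5 we obtain graphs $\xi_n>0$ in $W^s(C)$ and $\zeta_n>0$ in $W^s(C')$, defined over $|\theta|\le20$, $|v|\le\delta$. They tend to zero in $C^1$ as functions of $(\theta,v,\eta)$. We need three further facts.

(a) *$\Phi$ maps the graph of $\zeta_m$ over $\mathcal R$ into the graph of $\zeta_m$.* For $m=0$, the graph continues a piece of stable manifold made of flow lines, and the claim follows from invariance of $W^s(C')$. The general case follows because $\Phi$ commutes with $\Phi_0$.

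(b) *Near a good parameter, $\xi_n(\theta,v)\asymp\gamma_i^{-n}$ when $\theta$ is a lift of $\theta(P_i)$.* On the orbit segment defining $\xi_n$ we have $u_n\asymp1$. The sum of $|u_j|+|v_j|+|\theta_j-\theta|$ is bounded by Lemma 5. So $u_n/u_0=\prod a_1(u_j,\theta_j,v_j)\asymp\gamma_i^n$.

(c) *For each large $m$, an iterate $G$ of $\Phi$ takes the graph of $\zeta_m$ over $\mathcal R$ into $\{u=0,\ |v|<\delta/2\}$ and changes differences of $\theta$ by less than $2$.* Take $\Phi_0^m$, followed by a fixed iterate close to a shift along the homoclinic orbit of the flow.

Lift $G$ so that this image lies over $|\theta|<20$. Pulling $\xi_n$ back by $G$ gives graphs $\xi_{m,n}$ in $W^s(C)$ over $\mathcal R$. As $n\to\infty$ they converge to $\zeta_m$ in $C^1$, uniformly in $\eta$.

**Step 4. Consequences of having no crossing.** Suppose that no point of any level curve gives a crossing. Let $H_m(t,\eta)$ be the value of $u-\zeta_m$ at $\varphi(t)$, for $0\le t\le9$.

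For the flow, $u(\varphi(t))$ is $d$ times a positive function. Hence, for large $m$, we have $\partial_dH_m\asymp1$ and $|\partial_eH_m|<\frac12\partial_dH_m$. Also, $H_m$ has opposite signs on the two sides $d=\mathrm{const}$ of the square. On each level curve, $H_m(t,\cdot)$ therefore has a unique zero $d=d_m(t)$, and
$$H_m(t,\eta)\asymp d-d_m(t). \tag{8}$$

By (a), $d_m(t+1)=d_m(t)$. If $d_m$ were not constant, then at an intermediate value of $d$ the function $H_m$ would alternate in sign at four points of $L$. Replacing $\zeta_m$ by $\xi_{m,n}$ with $n$ large would give a crossing.

So $d_m$ is constant. Each level curve thus has a point $\eta_m$ at which the entire arc $L$ lies in the graph of $\zeta_m$. Since $0<\zeta_m\to0$, infinitely many of these points are distinct.

**Step 5. One of the points $\eta_m$ is good.** The point $\eta_m$ lies on the curve $Z_m=\{H_m(0,\eta)=0\}$. This is a graph $d=d(e)$ with Lipschitz constant at most $1/2$, and it does not depend on the level curve.

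The parameters that are not good form the zero set of a non-zero real analytic function. Within the square, this set is a finite union of points, arcs $d=d(e)$ of slope at most $1$, and arcs $e=e(d)$ of slope at most $1$.

An arc of the last kind meets each $Z_m$ at most once. There are countably many such intersection points, so some level curve avoids them all. An arc of the other kind meets this level curve at most once. Hence all but finitely many of the distinct points $\eta_m$ on it are good.

**Step 6. The contradiction.** Fix such a good point $\eta_m$ and move slightly along its level curve. By (8) and (c), on one side of $\eta_m$ we have
$$u\asymp|d-d_m|$$
at all points of $G(L)$, and in particular $u>0$.

Using (7), fix $\gamma$ strictly between $\gamma_1(\eta_m)$ and $\gamma_2(\eta_m)$. Take $|d-d_m|=\gamma^{-n}$ with $n$ large. By (b), the curve $G(L)$ lies below the graph of $\xi_n$ at every lift of $\theta(P_1)$, and above it at every lift of $\theta(P_2)$.

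By (c), $\theta$ increases by more than $6$ along $G(L)$. So $u-\xi_{m,n}$ alternates in sign at four successive points of $L$. This is a crossing on a level curve, contrary to our assumption. ∎

## 4. Construction of the wild set

In this section we prove Theorem 4. Now $(u,\theta,v)$ are the coordinates (4) near $C$, chosen so that $g(\theta)=\theta+\rho$. Reversing $\theta$ if necessary, we assume that $\psi\to+\infty$ at both ends of $I$.

### 4.1. Transport of phases

The *phase* of an arc in $W^u(C)$ is the lifted function $\theta^u$ along it.

**Lemma 9.** *Let a surface $S$ cross $W^u(C)$ transversally along a compact regular arc with phase $\phi(t)$, and let $b\in\mathbb R$.*

1. *Suitable preimages of $S$ contain immersed rectangles arbitrarily $C^1$-close to the map $(t,v)\mapsto(0,\phi(t)+b,v)$, $|v|\le\delta$.*
2. *If $\phi(t)+b\in I$ for all $t$, then a preimage of $S$ crosses $W^u(C)$ transversally along a regular arc whose phase is arbitrarily close to $\psi(\phi(t)+b)+\mathrm{const}$.*

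*Part 1 also holds for a single curve in place of $S$, and with time reversed.*

*Proof.* Take a preimage so that the arc lies in $v=0$. This shifts its phase by a constant. Parametrize $S$ near the arc as $(u(t,v),\theta(t,v),v)$.

By Lemma 5 and the implicit function theorem, the conditions $u_n=u(t,v_n)$ and $\theta_n=\theta(t,v_n)$ determine an orbit segment for each $(t,v_0)$. It satisfies
$$u_0=o(1),\qquad \theta_0=\phi(t)-n\rho+o(1)$$
in $C^1$ as $n\to\infty$.

For fixed $t$ the initial points form a regular curve, so $\partial v_n/\partial v_0\ne0$ along it. Thus $(t,v_0)\mapsto(t,v_n)$ is a local diffeomorphism, and the new rectangle is immersed. Choosing $-n\rho$ close to $b$ modulo $1$ proves part 1.

For part 2, choose $k$ such that $\Phi^k$ takes the relevant compact part of the arch into the interior of $W^s_{loc}(C)$. Apply part 1 with $b+k\rho$. The curves $t=\mathrm{const}$ are then close to strong stable leaves which cross $W^u(C)$ transversally on this image of the arch. These intersections persist and depend smoothly on $t$. ∎

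### 4.2. Return maps

Since $I$ is bounded, $\psi'$ takes every real value. For $K=4$ or $K=1/2$, choose a point of the arch where $\psi'=K$. On its orbit take points $q^-\in W^u_{loc}(C)$ and $q^+=\Phi^k(q^-)\in W^s_{loc}(C)$.

By the transversality in the definition of an arch, the functions
$$w=u\circ\Phi^k,\qquad \vartheta=\theta\circ\Phi^k-\theta(q^+),\qquad v$$
are coordinates near $q^-$. On the line $w=v=0$ we have $\theta=\theta(q^-)+K\vartheta+o(\vartheta)$. Measure $\vartheta$ in units of a small number $r$, and $w,v$ in units of $r^2$. Then, on bounded sets of the rescaled coordinates,
$$\theta=\theta(q^-)+r\,(K\vartheta+o(1))\quad\text{in }C^1\text{ as }r\to0.$$

Fix $r$. Given $\beta$, there are arbitrarily large $n$ for which $\theta(q^+)-\theta(q^-)+n\rho$ is as close as we wish to $r\beta$ modulo $1$. By Lemma 5 and the implicit function theorem, the return map $\Psi_\beta=\Phi^{n+k}$ then has a branch
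$$w=E_1,\qquad \vartheta=K\bar\vartheta-\beta+E_2,\qquad \bar v=E_3. \tag{9}$$
The $E_i$ are functions of $(\bar w,\bar\vartheta,v)\in[-1,1]^3$, with $C^1$-norms as small as we wish. Any finite collection of these formulas persists under $C^1$-small perturbations of $\Phi$.

First take $K=4$ and $\beta\in\{-2,-1,0,1,2\}$, with distinct values of $n$. Solving for $\bar\vartheta$ turns (9) into a contraction $(\bar w,\vartheta,v)\mapsto(w,\bar\vartheta,\bar v)$ of the cube into its interior. So every bi-infinite sequence of symbols $\beta$ determines exactly one orbit in the cube.

The cone $|d\vartheta|,|dv|\le|dw|$ is forward invariant and expanded. Its complement is backward invariant and expanded backward. These orbits therefore generate a transitive hyperbolic set $\Lambda$ with one-dimensional unstable manifolds. Any point with an infinite backward orbit in the cube, under the maps $\Psi_\beta$, lies in $W^u(\Lambda)$.

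Let $P$ be the fixed point of $\Psi_0$. Its local stable manifold is a graph over $(\vartheta,v)$, $C^1$-close to $w=0$. Sequences that are eventually zero in the past are dense, so $W^u(\Lambda)\subset\overline{W^u(P)}$.

Next take $K=1/2$ and $\beta=0$, in the corresponding second cube. Now (9) is itself a contraction and gives a hyperbolic periodic point $Q$. Its local unstable manifold is $C^1$-close to the square $v=0$. Its local stable manifold is $C^1$-close to the $v$-axis.

### 4.3. The tangency

We work in the first cube. A *vertical curve* is a graph $(w(v),\vartheta(v))$ over $|v|\le1$, with $|w|\le1/2$ and both slopes at most $1$. Its *position* is $\vartheta(0)$.

By (9), if the position $a$ satisfies $|a|\le0.9$, then the preimage of the curve under $\Psi_\beta$ contains a vertical curve with position within $0.1$ of $4a-\beta$. When $|a|\le0.6$, we can take for $\beta$ the integer nearest to $4a$. The new position is then again in $[-0.6,0.6]$. Repeating this indefinitely, we obtain:
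$$\text{every vertical curve with position in }[-0.6,0.6]\text{ meets }W^u(\Lambda). \tag{10}$$

A *fold* is an immersed $C^1$ rectangle made of vertical curves indexed by $t$ in a compact interval, with the following conditions on the position. It equals $0.9$ at both ends, is at most $0.9$ in between, and has its minimum in $[-0.6,0.6]$.

*The manifold $W^s(P)$ contains a fold.* It crosses $W^u_{loc}(C)$ transversally along an arc with non-constant phase. Near an end of $I$, the function $\psi$ varies by more than $|I|+1$ on arbitrarily short intervals. Part 2 of Lemma 9, applied to a subarc, thus gives an arc of transverse intersection whose phase varies by more than $|I|$.

Next choose a compact interval in $I$ which contains a minimum point of $\psi$, and at both ends of which $\psi>\min\psi+1$. Apply part 2 again, to a subarc whose shifted phase runs across this interval. We get an arc whose phase at both ends exceeds its minimum by more than $1/2$.

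Restrict to a subarc around the minimum on which this excess is at most $0.95r$, with equality at the ends. Apply part 1, placing the minimum at $\theta(q^+)$, and pull back by $\Phi^k$. The result is a family of vertical curves with minimal position near $0$ and end positions near $0.95$. It contains a fold. The same holds for all $C^1$-close maps, because compact parts of $W^s(P)$ vary continuously in $C^1$.

*Every fold is tangent to $W^u(\Lambda)$.* Let $S_0$ be a fold, and choose $\beta$ nearest to four times its minimal position. The preimage family under $\Psi_\beta$ is immersed, by the argument in Lemma 9. Its minimal position is in $[-0.6,0.6]$, and its end positions are at least $3.6-2-0.1>0.9$. So it contains a fold $S_1$. Continuing, we get folds
$$S_{j+1}\subset\Psi_{\beta_j}^{-1}(S_j).$$

Consider the point of $S_j$ where $v=0$ and the position is minimal. There the $t$-derivative is a non-zero tangent vector with $d\vartheta=dv=0$, so it lies in the unstable cone. Push it forward to $S_0$ and normalize it. All intermediate images stay in the cone.

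As $j\to\infty$, a subsequence converges to a unit vector tangent to $S_0$ at some point $q$. The backward orbit of $q$ under $\Psi_{\beta_0}^{-1},\Psi_{\beta_1}^{-1},\dots$ stays in the cube, and all preimages of the vector stay in the unstable cone. Hence $q\in W^u(\Lambda)$, and the vector is tangent to the unstable leaf through $q$. This proves part 1 of Theorem 4.

### 4.4. The remaining intersections

The strong stable leaves near $q^+$ pull back to the vertical curves $w=0$, $\vartheta=\mathrm{const}$. The strong unstable leaves near $q^-$ cross $W^s_{loc}(P)$ transversally. Since $\rho$ is irrational, every phase reaches any given open interval in a bounded number of steps, in either direction of time.

Together with (10), this gives two statements, valid for all $C^1$-close maps:

- every curve $C^1$-close to a local strong stable leaf of $C$ meets $W^u(\Lambda)$;
- every curve $C^1$-close to a local strong unstable leaf of $C$ crosses $W^s(P)$ transversally.

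By the inclination lemma, any curve transverse to $W^u(C)$, however short, has preimages containing curves of the first kind. So $W^u(C)\subset\overline{W^u(\Lambda)}\subset\overline{W^u(P)}$. Likewise, any curve transverse to $W^s(C)$ has images containing curves of the second kind. This proves part 3.

Finally, $W^s(Q)$ is a curve transverse to $W^u(C)$, and $W^u(Q)$ contains a curve transverse to $W^s(C)$. The same two statements give part 2. ∎

## 5. Transitivity of the attractor

We make our choices in the following order:

1. $\eta_0$ close to $\eta_*$;
2. $D$ close to $\mathcal A_0$;
3. a small neighbourhood of $(\tau_0,\eta_0)$;
4. a large even $N$, and the Hénon map with a crossing given by the proof of Theorem 3.

Below, $f$ is this map or any sufficiently $C^1$-close diffeomorphism, and $\Phi=f^{2N}$.

**Lemma 10.** *$W^u(C)$ is dense in $\mathcal A$.*

*Proof.* By (3), a point of $\mathcal A_0\cap\Pi$ with $|U|>0.9$ is mapped to one with $|U|<0.9$. So every flow orbit in $\mathcal A_0\setminus\{O\}$ meets $\{|U|\le0.9\}$. By (W), the strong stable leaf of each point of $\mathcal A_0\setminus\{O\}$ then crosses $W^u(\Gamma)$, and it does so transversally.

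Fix a small neighbourhood $\mathcal V$ of $O$. By compactness and continuity of the leaves, there is $j_0$ with the following property. For every $q\in\mathcal A\setminus\mathcal V$, the local strong stable leaf of some $\Phi^j(q)$, $0\le j\le j_0$, meets $W^u(C)$.

If the backward orbit of $q\in\mathcal A$ is outside $\mathcal V$ infinitely often, contraction of these leaves gives $q\in\overline{W^u(C)}$. Otherwise $q\in W^u(O)$. The inclination lemma then gives the same conclusion, since $W^u(C)$ crosses $W^s(O)$ transversally. ∎

The next lemma is a version of the area argument of Turaev and Shilnikov [3, 5].

**Lemma 11.** *Every open disc $\Delta\subset W^u(C)$ meets $W^s(O)$.*

*Proof.* Since $A\ne0$, the butterfly at $\eta_*$ has a dominated splitting $E^{ss}\oplus E^{cu}$, with both loops tangent to $E^{cu}$ [23]. Near the butterfly, fix a narrow cone field around $E^{ss}$ and a time $t_1$ such that $DX^{-t_1}$ maps the cones strictly into themselves. These choices do not depend on $\eta_0$. Call an arc *steep* if it is tangent to the cones.

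Put $F=f^2$ and $k_1=\lfloor t_1/(2s)\rfloor$. Then $F^{-k_1}$ takes short steep arcs with ends in $\mathcal A$ to steep arcs. The intermediate iterates stretch them by a bounded factor.

Suppose $\Delta$ misses $W^s(O)$. After iterating and shrinking it, we may assume that it lies away from $O$ and that no short steep arc joins two of its points. Every orbit from $\Delta$ makes infinitely many turns along the two loops. Each finite initial sequence of loops is locally constant on $\Delta$, so the whole sequence is the same for all its points.

Let $\pi(\sigma)$, $\sigma\ge0$, be the corresponding path along the butterfly, parametrized by arc length. To each $q\in\Delta$ we can assign numbers $\sigma_k(q)$ with $\sigma_0=0$ and
$$|F^k(q)-\pi(\sigma_k(q))|\le\omega,\qquad|\sigma_{k+1}(q)-\sigma_k(q)|\le\omega.$$
Our choices make $\omega$ as small as we wish.

Short chords of $\pi$ are nearly parallel to $E^{cu}$ and comparable in length to the arcs they subtend. This holds also at the corners at $O$. Hence there is $\varrho>0$, depending only on the butterfly, with the following property. If
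$$|\sigma_k(q)-\sigma_k(q')|\le\varrho,\ \text{ and a steep arc of length}\le\varrho\text{ joins }F^k(q),\,F^k(q'), \tag{11}$$
then both this difference and this length are $O(\omega)$.

During the preceding $k_1$ steps the arc keeps length $O(\omega)$. The difference of the $\sigma$'s changes by at most $2\omega$ per step, so the chord estimate keeps it $O(\omega)$ too. Since $\omega\ll\varrho$, (11) at step $k$ implies (11) at step $k-k_1$. It fails at step $0$ for $q\neq q'$, so it fails at every multiple $k$ of $k_1$.

For such $k$, divide $F^k(\Delta)$ into $O(k)$ parts, on each of which $\sigma_k$ varies by less than $\varrho/2$. Each part has diameter less than $\varrho$, so it projects injectively along a fixed steep direction. Its tangent planes $E^{cu}$ are uniformly transverse to that direction, so its area is bounded. Thus $F^k(\Delta)$ has area $O(k)$. This contradicts the exponential expansion of areas in $E^{cu}$. ∎

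*Proof of Theorem 1.* For the Hénon map given by Theorem 3, the restriction of $\Phi$ to $C$ is a $C^5$ circle diffeomorphism with rotation number of bounded type. By the Herman–Yoccoz theorem [24], it is $C^3$-conjugate to a rotation. So Theorem 4 applies. The $f$-orbits of $\Lambda$ and $Q$ lie in $\mathcal A$ and give properties 2 and 3 for all $C^1$-close maps. Pseudohyperbolicity was established in Section 1.2.

To prove transitivity, take two open sets that meet $\mathcal A$. By Lemma 10, the first contains a disc $\Delta\subset W^u(C)$. By Lemma 11, $\Delta$ meets $W^s(O)$, and the intersection is transverse because $\Delta$ is tangent to $E^{cu}$.

The images of $\Delta$ therefore contain curves arbitrarily close to $L$. The crossing persists under perturbation, so these curves meet $W^s(C)$. Thus $\Delta$ meets $W^s(C)$, again transversally. By part 3 of Theorem 4, $\Delta$ crosses $W^s(P)$ transversally, and its images accumulate on all of $W^u(P)$.

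By the same part and Lemma 10, $W^u(P)$ is dense in $\mathcal A$. Hence some image of $\Delta\subset\mathcal A$ meets the second open set. So $\mathcal A$ has a dense orbit.

All these conclusions hold on a $C^1$-neighbourhood of the map, and hence on an open set of parameters. As $N\to\infty$ we have $s\to0$, so the parameters tend to $p_*$. ∎

## 6. Appendix

### 6.1. Proof of Lemma 2

Let $(x_*,x_*,x_*)$ be a fixed point, so that $M_1=x_*^2+(1-B-M_2)x_*$. Let $S$ be the shift of sequences. The deviations $w_n=x_n-x_*$ satisfy $\chi(S)w_n=-w_{n+2}^2$, where $\chi(t)=t^3+2x_*t^2-M_2t-B$.

Define the parameters by $\chi=\chi_1\chi_2$, where
$$\chi_1=t-1+\alpha s,\qquad \chi_2=(t+1)^2-\lambda s(t+1)-s^2.$$
The factors are coprime, and $\partial M_1/\partial x_*=\chi(1)\ne0$ for small $s>0$. So this is a local diffeomorphism of parameters.

Put $a_n=\chi_1(S)w_n$, $b_n=a_{n+1}+a_n$ and $c_n=\chi_2(S)w_n$. Then
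$$\bar a=-a+b,\qquad \bar b=-b+\lambda sb+s^2a-w_{n+2}^2,\qquad \bar c=(1-\alpha s)c-w_{n+2}^2.$$
Here $w_{n+2}$ is linear in $(a,b,c)$ and equals $(c+3b-2a)/4$ at $s=0$.

With $h=\sqrt s$, set $a=4h^3x$, $b=-4h^5y$ and $c=-4h^4z$. Then $w_{n+2}=-2h^3x-h^4z+O(h^5)$, and
$$\begin{aligned}
\bar x&=-(x+sy),\\
\bar y&=-\big(y+s(x-\lambda y-xz)\big)+hx^2+O(h^3),\\
\bar z&=z+s(-\alpha z+x^2)+O(h^3).
\end{aligned}$$
Taking $y-hx^2/2$ as the new $y$ removes the term $hx^2$ and changes the other terms by $O(h^3)$. ∎

### 6.2. Proof of Lemma 5

Write the first equation of (4) as $u=\bar u\,a_0(\bar u,\theta,v)$, with $0<a_0\le\kappa$. Fix $\kappa<\kappa_1<\kappa_0<1$, and $a>1$ with $a^2\kappa_1<\kappa_0$. If $dg/d\theta$ is close enough to $1$, the first and second derivatives of $g^j$, including those in the parameters, are $O(a^j)$.

Consider sequences with the given $u_n,v_0$ and with $|u_j|\le\delta\kappa^{n-j}$, $|v_j|\le\delta\kappa^j$. Every orbit segment in the coordinate neighbourhood satisfies these bounds. Use the norm
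$$\max_j\max\big(\kappa_1^{\,j-n}|u_j|,\ \kappa_1^{-j}|v_j|\big).$$

Given such a sequence, compute the $\theta_j$ from $\theta_0$ by (4). Their Lipschitz constants with respect to the sequence are $O(na^n\kappa_1^n)$. Define a new sequence by
$$u_j^{new}=u_{j+1}\,a_0(u_{j+1},\theta_j,v_j),\qquad v_{j+1}^{new}=v_j\,a_3(u_j,\theta_j,v_j).$$
This operator preserves the bounds, and for large $n$ its Lipschitz constant is $\kappa/\kappa_1+O(\delta)<1$. Its unique fixed point is the required orbit segment.

The derivatives of the fixed point in the data and the parameters are $O(a^n)$ in the same norm. Hence $u_0$, $v_n$ and all products $u_jv_j$ are $O(a^n\kappa_1^n)$ in $C^1$. Finally,
$$\theta_j-g^j(\theta_0)=\sum_{i<j}\Big[g^{\,j-i-1}\big(g(\theta_i)+u_iv_ia_2\big)-g^{\,j-i-1}\big(g(\theta_i)\big)\Big],$$
which is $O(na^{2n}\kappa_1^n)=O(\kappa_0^n)$ in $C^1$. ∎
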